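# The intrinsic parabolic Harnack inequality for the p-Laplacian: a characterization for all 1 < p < ∞

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avelin, Capogna, Citti and Nyström proved that volume doubling and a Poincaré inequality imply the intrinsic Harnack inequality for the parabolic $p$-Laplacian when $p\ge2$. We give necessary and sufficient conditions for every $p\in(1,\infty)$, in a setting that includes vector fields, upper gradients and fractals. For $p>2$ we show that the Harnack inequality implies doubling, which answers a question of Elenius for this equation. For $p<2$ we find the exact volume growth condition that replaces $p>2N/(N+1)$.

## 1. Setting and results

### Spaces

Fix $1<p<\infty$. Let $(X,d)$ be a locally compact length space with a Radon measure $\mu$ of full support, and put $V(x,r)=\mu(B(x,r))$. We work with a regular local $p$-Dirichlet space in the sense of [EM, EB]. This is a subspace $\mathcal F\subset L^p(\mu)$, with a finite Borel measure $\Gamma(f)$ for each $f\in\mathcal F$, satisfying the following axioms.

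- **(A1)** $\mathcal F$ is complete in the norm $(\|f\|_p^p+\Gamma(f)(X))^{1/p}$. The space $\mathcal F\cap C_c(X)$ is dense in $\mathcal F$ and uniformly dense in $C_c(X)$.
- **(A2)** $f\mapsto\Gamma(f)(E)^{1/p}$ is a seminorm for every Borel set $E$.
- **(A3)** If $g$ is $L$-Lipschitz and $g(0)=0$, then $g\circ f\in\mathcal F$ and $\Gamma(g\circ f)\le L^p\Gamma(f)$.
- **(A4)** If $f$ is a.e. constant on an open set $U$, then $\Gamma(f)(U)=0$.
- **(A5)** If $f_n\to f$ in $L^p$ and $\sup_n\Gamma(f_n)(X)<\infty$, then $f\in\mathcal F$ and $\Gamma(f)(E)\le\liminf\Gamma(f_n)(E)$ for every Borel set $E$.

The model examples of [ACCN] correspond to $\Gamma(f)=|\mathbf Xf|^p\mu$. Other examples are given by minimal upper gradients and by self-similar energies on fractals; see [EM].

The space $\mathcal F_{\rm loc}(\Omega)$ consists of the functions that agree with an element of $\mathcal F$ on each open $U\Subset\Omega$. By (A2) and (A4), $\Gamma$ extends to it. A *cutoff for $U\subset U'$* is a function $\varphi\in\mathcal F$ with $1_U\le\varphi\le1_{U'}$.

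The space-time scaling is an increasing homeomorphism $\Psi$ of $[0,\infty)$ such that, for some $\beta\ge p$,
$$C_\Psi^{-1}(R/r)^p\le\Psi(R)/\Psi(r)\le C_\Psi(R/r)^\beta\qquad(0<r\le R).$$
The classical case is $\Psi(r)=r^p$.

To treat global and local statements together, let $R_0$ be either identically $\infty$ or a nonnegative 1-Lipschitz function. Assume that $B(x,r)$ is relatively compact and different from $X$ whenever $r<R_0(x)$. A property holds *for small balls* if, for some constant $\Lambda$, it holds whenever $0<r<R_0(x)/\Lambda$. Thus $R_0\equiv\infty$ means all balls. Taking for $R_0$ the distance to the complement of a relatively compact open set gives local statements as in [ACCN].

### Equations

Let $\Omega$ be open and let $I$ be an open interval. We consider functions $u\in L^\infty_{\rm loc}(\Omega\times I)\cap C(I;L^2_{\rm loc}(\Omega))$ such that $u(t)\in\mathcal F_{\rm loc}(\Omega)$ for a.e. $t$, and $t\mapsto\Gamma(u(t))(U)$ is locally integrable for $U\Subset\Omega$. Energies are measurable in $t$ by (A5). We do not require Bochner measurability in $\mathcal F$, which is automatic if $\mathcal F$ is separable.

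We call $u$ a **solution** if $\partial_tu\in L^2_{\rm loc}$ and, for a.e. $t$,
$$\int\partial_tu\,\psi\,d\mu+\tfrac1p\Gamma(u)(U)\le\tfrac1p\Gamma(u-\psi)(U)\tag{S}$$
for all open $U\Subset\Omega$ and all bounded $\psi\in\mathcal F$ with compact support in $U$. This is the equation $\partial_tu=\Delta_pu$.

We call $u$ a **$Q$-quasiminimizer** if
$$\frac12\Big[\int w^2\varphi\,d\mu\Big]_{t_1}^{t_2}+\frac1Q\int_{t_1}^{t_2}\Gamma(w)(U)\,dt\le Q\int_{t_1}^{t_2}\Gamma((1-\varphi)w)(U)\,dt\tag{Q}$$
for all $w=(u-k)_\pm$ with $k\in\mathbb R$, all $t_1<t_2$, all open $U\Subset\Omega$, and all $\varphi\in\mathcal F$ with $0\le\varphi\le1$ and compact support in $U$.

The first class is deliberately narrow and the second deliberately wide. Solutions satisfy (Q), by (2.3) below. So do the weak solutions of $\partial_tu=-\sum X_i^*\mathcal A_i(x,t,u,\mathbf Xu)$ studied in [ACCN], which are shown there to be locally bounded. To see this, test with $\pm\varphi w$ using Steklov averages, write $\varphi w=w-(1-\varphi)w$, and apply Young's inequality.

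A class of functions satisfies the **intrinsic Harnack inequality (H)** if there are $\theta>0$ and $A\ge\max(2,4\theta)$ with the following property. For each $u\ge0$ in the class, a.e. $(x,t)$ with $k=u(x,t)>0$, and every small ball $B(x,r)$, put $\tau=k^{2-p}\Psi(r)$. If
$$B(x,Ar)\times(t-A\tau,t+A\tau)\Subset\Omega\times I,$$
then
$$u\ge k/A\quad\text{a.e. on }B(x,r)\times(t+\theta\tau,t+2\theta\tau).$$

### The theorem

Consider the following conditions on small balls, with constants $C$ and $\sigma\ge3$.

**(V)** There is $a>0$ with $a(2-p)<1$ such that
$$V(x,R)\le C\big(\Psi(R)/\Psi(r)\big)^aV(x,r)\qquad(0<r\le R).$$
For $p\ge2$ this is exactly volume doubling.

**(PI)** For $B=B(x,r)$ and $f\in\mathcal F$,
$$\int_B|f-f_B|^p\,d\mu\le C\Psi(r)\Gamma(f)(\sigma B).$$

**(CS)** For $B=B(x,r)$ there is a cutoff $\varphi$ for $B\subset2B$ such that, for all $f\in\mathcal F\cap C_c(X)$,
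$$\int|f|^p\,d\Gamma(\varphi)\le C\Gamma(f)(\sigma B)+\frac C{\Psi(r)}\int_{\sigma B}|f|^p\,d\mu.$$

**Theorem.** *For every $1<p<\infty$ the following are equivalent.*

*(a) Conditions (V), (PI) and (CS) hold.*

*(b) Solutions satisfy (H).*

*If $p\ge2$, they are also equivalent to:*

*(c) For every $Q\ge1$, the $Q$-quasiminimizers satisfy (H).*

*In each implication the constants depend only on $p,\beta,C_\Psi$, the constants in the hypothesis, and $Q$ where it occurs.*

For vector fields and upper gradients with $\Psi(r)=r^p$, Lipschitz cutoffs give (CS). Under doubling, (PI) is then equivalent to the weak $(1,p)$-Poincaré inequality [HK]. This gives the following.

**Corollary.** *In these settings, (H) holds for the $p$-Laplacian if and only if the weak $(1,p)$-Poincaré inequality holds and*
$$V(x,R)\le C(R/r)^NV(x,r)\quad\text{for some }N>0\text{ with }p>\frac{2N}{N+1}.$$
*In particular, for $p\ge2$ the doubling and Poincaré hypotheses of [ACCN, Theorem 1.1] are both necessary.*

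### Previous results and what is new

For $p=2$ the characterization is due to Grigor'yan [G] and Saloff-Coste [SC], and to Barlow, Bass and Kumagai [BBK] for general scalings. In $\mathbb R^N$, (H) holds exactly when $p>2N/(N+1)$; see [DK, DGV, K]. For $p\ge2$ and $\Psi(r)=r^p$, sufficiency of doubling and Poincaré was proved in [ACCN] for vector fields, and by Herán [He] for quasiminimizers with upper gradients.

Elenius and Kinnunen [EK] characterized the non-intrinsic Harnack inequality for Trudinger's equation. The best previous result for (H) is due to Elenius [E]: for upper gradients and $p>2$, *if $\mu$ is assumed doubling*, then (H) is equivalent to the Poincaré inequality. He also treats doubly nonlinear slow diffusion, and he poses as an open problem whether the intrinsic Harnack inequality implies doubling.

The theorem goes beyond these results in three ways.

1. It solves that problem for the $p$-Laplacian on locally compact spaces (Proposition 3.2).
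2. It characterizes (H) in the singular range $1<p<2$. The strict inequality $a(2-p)<1$ is necessary in every space.
3. It proves both directions for general $p$-energies and scalings, where there may be no gradient and no Lipschitz cutoffs.

For an example of the last point, Eriksson-Bique [EB] proved the following for complete doubling spaces with $\Psi(r)=r^\beta$. If (PI) holds and all balls have continuous cutoffs for $B\subset 2B$ of energy at most $CV(x,r)/r^\beta$, then (CS) holds. The $p$-energy of [MS] on the Sierpiński carpet satisfies these hypotheses with its walk dimension $\beta_p$. So (H) holds on the carpet exactly when $(2-p)\log8/\log3<\beta_p$. The proof of the theorem does not use [EB].

We do not treat doubly nonlinear equations, time-dependent coefficients when $p<2$, or the behaviour of the constants as $p\to2$.

Several classical devices appear below. They are De Giorgi iteration, Maz'ya truncation, Widman's hole filling, Krylov–Safonov point selection, the Kusuoka–Stroock use of the Neumann flow, and the Bénilan–Crandall homogeneity argument. The exponential change of variables comes from [DGV, K], and the idea of building cutoffs from the heat flow comes from [BBK].

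### Conventions

Each argument uses only balls within a bounded multiple of a given ball. After enlarging $\Lambda$, all of them are small.

*Normalizing* at a ball $B(x,r)$ and a level $k$ means replacing $d,\Psi,\mu,\Gamma,u,t$ by
$$\frac dr,\quad\frac{\Psi(r\,\cdot)}{\Psi(r)},\quad\frac\mu{V(x,r)},\quad\frac{\Psi(r)\Gamma}{V(x,r)},\quad\frac uk,\quad\frac t{k^{2-p}\Psi(r)}.$$
This preserves all definitions and constants. We then write $B_s=B(x,s)$. We have $\mu(B_1)=\Psi(1)=1$, and $c\rho^\beta\le\Psi(\rho)\le C\rho^p$ for $\rho\le1$. The measure $\mu\times dt$ is denoted by $|\cdot|$.

## 2. Calculus and gradient flows

Given countably many functions, choose a measure $m$ dominating their energy measures and write $|Df|=(d\Gamma(f)/dm)^{1/p}$. Applying (A2) on sets where the densities are almost constant gives $|D(f+g)|\le|Df|+|Dg|$.

**Lemma 2.1.** *Bounded functions in $\mathcal F_{\rm loc}$ form an algebra. If $f,g\in\mathcal F_{\rm loc}$, $f$ is continuous and $g$ is bounded, then*
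$$|D(fg)|\le|f||Dg|+2\|g\|_\infty|Df|,\qquad|D(|f|^p)|\le p|f|^{p-1}|Df|.\tag{2.1}$$
*For all $f,g\in\mathcal F_{\rm loc}$,*
$$\Gamma(f\wedge g)+\Gamma(f\vee g)=\Gamma(f)+\Gamma(g).\tag{2.2}$$

*Proof.* For bounded $f,g$, scale both sup norms to one and apply (A3) to $4fg=(f+g)^2-(f-g)^2$. This gives
$$|D(fg)|\le2\|f\|_\infty|Dg|+2\|g\|_\infty|Df|.$$
By locality the norms may be taken over any open set under consideration. On an open set where $|f-c|<\varepsilon$, write $fg=cg+(f-c)g$. Covering by such sets and letting $\varepsilon\to0$ gives the first part of (2.1). The same localization of (A3) gives the second.

For (2.2) we may assume $f,g\in\mathcal F$. Put $h=f-g$. Since $f\vee g=g+h_+=f+h_-$ and $f\wedge g=f-h_+=g-h_-$, it suffices to show that $\Gamma(h_+)\perp\Gamma(h_-)$.

Choose continuous $h_n\to h$ in $\mathcal F$ with $\|h_{n+1}-h_n\|_{\mathcal F}\le4^{-n}$. Then $G=\sum2^n|h_{n+1}-h_n|$ is lower semicontinuous and belongs to $\mathcal F$. If $v\in\mathcal F$ and $0\le v\le1$, then $(v-G/j)_+$ vanishes on the open set $\{G>j\}$. So (A5) gives $\Gamma(v)(\{G=\infty\})=0$. By truncation the same holds for $h_\pm$.

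On $\{G\le j\}$ the $h_n$ converge uniformly to a function $\tilde h$. For large $n$, $(h_n-\varepsilon)_+$ therefore vanishes near $E_j=\{G\le j,\ \tilde h\le0\}$. By (A5), $\Gamma(h_+)(E_j)=0$. Hence $\Gamma(h_+)$ is carried by $\{G<\infty,\ \tilde h>0\}$. Likewise $\Gamma(h_-)$ is carried by $\{G<\infty,\ \tilde h<0\}$. ∎

Let $u$ be a solution, $w=(u-k)_+$, and $\varphi\in\mathcal F$ with $0\le\varphi\le1$. By (2.2),
$$\Gamma(u)=\Gamma(u\wedge k)+\Gamma(w),\qquad\Gamma(u-\varphi w)=\Gamma(u\wedge k)+\Gamma((1-\varphi)w).$$
If $\varphi w$ has compact support in $U$, then (S) gives
$$\frac12\frac d{dt}\int w^2\varphi\,d\mu+\frac1p\Gamma(w)(U)\le\frac1p\Gamma((1-\varphi)w)(U).\tag{2.3}$$
The functions $c\pm u$ are also solutions. Hence solutions are $p$-quasiminimizers, and **(c) implies (b)**.

For a relatively compact ball $U$ we use two functionals.

- *Neumann:* $J(f)=\Gamma(f)(U)/p$, on bounded $f\in\mathcal F_{\rm loc}(U)$ of finite energy.
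- *Dirichlet:* $J(f)=\Gamma(f)(X)/p$, on bounded $f\in\mathcal F$ vanishing off $U$.

**Lemma 2.2.** *In either case there is a semigroup $P_t$ on the nonnegative functions in the domain of $J$, with the following properties.*

1. *$0\le P_tf\le\|f\|_\infty$ and $\int P_tf\le\int f$. If $f\le g+c$ for a constant $c\ge0$, then $P_tf\le P_tg+c$.*
2. *$J(P_tf)\le J(f)$ and $\|P_tf-f\|_2^2\le tJ(f)$.*
3. *$P_t(\lambda f)=\lambda P_{\lambda^{p-2}t}f$ for $\lambda>0$. If $p<2$ and $0<t\le t'$, then*
$$P_tf\ge(t/t')^{1/(2-p)}P_{t'}f.\tag{2.4}$$
4. *For a.e. $t$, the function $u(t)=P_tf$ satisfies $\int\partial_tu\,\psi\,d\mu+J(u)\le J(u-\psi)$ for all $\psi$ in the domain. So $u$ is a solution on $U\times(0,\infty)$. If $f$ equals a constant on an open set $W\subset U$, then $u$, extended by that constant for $t\le0$, is a solution on $W\times\mathbb R$.*

*Proof.* Fix $M$ larger than the sup norms of the data. Set $J=\infty$ off the domain and off $\{|f|\le M\}$. Then $J$ is convex on $L^2(U)$. It is lower semicontinuous by (A5); in the Neumann case, first multiply by cutoffs and then exhaust $U$.

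We use the standard theory of convex gradient flows [B, Chapters III–IV]. For $J(f)<\infty$ there is a unique $u\in W^{1,2}_{\rm loc}([0,\infty);L^2(U))$ with $u(0)=f$ and $-u'\in\partial J(u)$ a.e. It satisfies
$$J(u(t))+\int_0^t\|u'\|_2^2=J(f),\qquad u(t)=\lim_n(\mathcal R_{t/n})^nf,$$
where $\mathcal R_hf$ is the unique minimizer of $J(v)+\|v-f\|_2^2/(2h)$. This gives (2).

It suffices to prove (1) for $v=\mathcal R_hf$ and $z=\mathcal R_hg$. Truncation shows that $0\le v\le\|f\|_\infty$, so the choice of $M$ is irrelevant. The competitor $(v-\varepsilon)_+$ gives $2\int(v-f)(v\wedge\varepsilon)\le\varepsilon^2\mu(U)$. Dividing by $\varepsilon$ and letting $\varepsilon\to0$ yields $\int v\le\int f$.

Put $e=(v-z-c)_+$. By (2.2), $J(v-e)+J(z+e)=J(v)+J(z)$. Replacing $(v,z)$ by $(v-e,z+e)$ changes $\|v-f\|_2^2+\|z-g\|_2^2$ by $-2\int e(c+g-f)\le0$. Uniqueness of minimizers forces $e=0$.

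The identity in (3) follows from $\mathcal R_h(\lambda f)=\lambda\mathcal R_{\lambda^{p-2}h}f$. Since $P_t(\lambda f)\le P_tf$ for $\lambda\le1$, it implies (2.4).

For (4), use the subgradient inequality at $u-\varepsilon\psi$, which is bounded by $M$ for small $\varepsilon$, and then use convexity. The extension is locally $W^{1,2}$ in time and satisfies (S) trivially for $t<0$. ∎

## 3. Necessity: (b) implies (a)

Assume (b). All flows in this section are Neumann flows.

**Lemma 3.1.** *Over $\{R_0>0\}$, solutions have continuous representatives, and these satisfy (H) at every point. There is $\delta_0\in(0,1)$ with the following property. If $B(x,r)$ is small and $0\le u\le1$ is a solution on $B(x,r)\times(t-\Psi(r),t+\Psi(r))$, then its oscillation on*
$$B(x,\delta_0r)\times(t-\delta_0\Psi(r),t+\delta_0\Psi(r))$$
*is at most $1/4$.*

*Proof.* Take $t=0$. Put $Z(r,\omega)=B(x,r)\times(-\omega^{2-p}\Psi(r),\omega^{2-p}\Psi(r))$ and $\lambda=1-1/(2A)$. We claim that, for a fixed $\delta_1$, essential oscillation at most $\omega$ on $Z(r,\omega)$ implies essential oscillation at most $\lambda\omega$ on $Z(\delta_1r,\lambda\omega)$.

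Normalize so that $r=\omega=1$ and $0\le u\le1$. Choose a point $(x',t')$ at which (H) holds for both $u$ and $1-u$, with $-2\varepsilon<t'<-\varepsilon$ and $x'$ very close to $x$. One of these two functions, $v$, has $k=v(x',t')\in[1/2,1]$. Define $\rho$ by $\frac32\theta k^{2-p}\Psi(\rho)=|t'|$.

For a small fixed $\varepsilon$, the cylinder required in (H) is compactly contained in $Z(1,1)$, and $\rho\ge c$. Hence $v\ge1/(2A)$ on $B_{c/2}\times(-\varepsilon/3,\varepsilon/3)$. This proves the claim.

Iteration gives the oscillation bound and continuity. Finally, (H) extends to every point by approximating it with points where (H) holds and using slightly smaller radii. ∎

Apply the lemma to the extension in Lemma 2.2(4). If $0\le f\le1$ and $f=c$ on $B(y,r)\subset U$, we get
$$|P_tf(y)-c|\le\tfrac14\qquad(0<t<\delta_0\Psi(r)).\tag{3.1}$$

**Proposition 3.2.** *If $p\ge2$, then $\mu$ is doubling on small balls.*

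For $p>2$, a direct Harnack chain fails because the required backward time grows as the solution decays. We show instead that a very heavy ball nearby would make level sets retreat from it faster than (3.1) permits.

*Proof.* Normalize so that $r=1$. Put $L=2A+2$, choose $y$ with $d(x,y)=L$, and use the flow in $U=B(y,2L)$. It suffices to prove
$$V(y,2)\le CV(x,1).\tag{3.2}$$
Indeed, exchanging $x$ and $y$ then gives $V(x,2)\le CV(y,1)\le C^2V(x,1)$.

For an integer $n\ge6$ put
$$s=\frac2n,\qquad\eta=\frac1{2n},\qquad T=2A\eta^{2-p}\Psi(3s).$$
Then $nT\le Cn^{p-1}\Psi(6/n)\le C/n$. Fix $n$, depending only on the constants, so that $nT<\delta_0\Psi(1/2)$.

In Steps 1 and 2, let $\rho\in[L-1,L+1]$ and $u(t)=P_tf$, where $f$ is in the domain and
$$0\le f\le1,\qquad\int f\le V(x,1),\qquad f=0\text{ on }B(y,\rho).$$

*Step 1. There is a constant $C_n$ such that*
$$u\le\varepsilon:=C_nV(x,1)/V(y,2)\quad\text{on }B(y,\rho-s)\times(0,\infty).$$

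Extended by zero, $u$ is a solution on $B(y,\rho)\times\mathbb R$. There, (H) applies with no restriction on time.

Suppose that $u(z,t)=k>0$ with $z\in B(y,\rho-s)$. Join $z$ to $y$ by a path of length less than $\rho-s$, and apply (H) along it with radius $s/(2A)$. The number of steps is bounded in terms of $n$ and $A$. Then apply (H) at $y$ with radius $2$, which is allowed because $2A<\rho$. At some time we obtain $u\ge k/C_n$ on $B(y,2)$. The mass bound in Lemma 2.2(1) gives $k\le\varepsilon$.

If $A\varepsilon>\eta$, then (3.2) holds. So suppose that $A\varepsilon\le\eta$.

*Step 2. We have $u(T)\le\eta$ on $B(y,\rho+s)$.*

Otherwise $k=u(z,T)>\eta$ for some $z$ in this ball. Since $p\ge2$, we have $Ak^{2-p}\Psi(3s)\le T/2$. So (H) applies in $U\times(0,\infty)$ at $(z,T)$ with radius $3s$. The ball $B(z,3s)$ meets $B(y,\rho-s)$. Step 1 therefore gives $k\le A\varepsilon\le\eta$, a contradiction.

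*Step 3.* Let $f_0$ be a cutoff for $B(x,1/2)\subset B(x,1)$, and define
$$f_{j+1}=(P_Tf_j-\eta)_+.$$
These functions are in the domain, take values in $[0,1]$, and have mass at most $V(x,1)$. By Step 2 and induction, $f_j=0$ on $B(y,L-1+js)$ for $j\le n$.

Since $P_Tf_j\le f_{j+1}+\eta$, Lemma 2.2(1) gives
$$P_{nT}f_0\le f_n+n\eta=f_n+\tfrac12.$$
Now $f_n$ vanishes on $B(y,L+1)$, which is a neighbourhood of $x$. So $P_{nT}f_0(x)\le1/2$. But (3.1) gives $P_{nT}f_0(x)\ge3/4$. This contradiction proves (3.2). ∎

**Proposition 3.3.** *If $p<2$, then (V) holds.*

*Proof.* Put $b=1/(2-p)$, let $r\le R$, and use the flow in $B(x,2AR)$. Let $u(t)=P_tf$, where $f$ is a cutoff for $B(x,r/2)\subset B(x,r)$. By (3.1), $u(x,t_0)\ge3/4$ at $t_0=\delta_0\Psi(r/2)/2$.

Let $s\in[r,R]$. The continuous function $u(x,t)^{2-p}/t$ is at least $1/(2A\Psi(s))$ at $t_0$, and it tends to zero as $t\to\infty$. Hence, for some $t\ge t_0$,
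$$k:=u(x,t)=\big(t/(2A\Psi(s))\big)^b.$$
Then (H) applies with radius $s$. It gives $u(t')\ge k/A$ on $B(x,s)$ for some $t'\in(t,2t)$. By (2.4),
$$u(t_0)\ge(t_0/2t)^b\,k/A\ge c\big(\Psi(r)/\Psi(s)\big)^b\quad\text{on }B(x,s).\tag{3.3}$$

Define $r_i$ by $\Psi(r_i)=2^{-i}\Psi(R)$, and take $r=r_j$. All the bounds (3.3) hold at the same time $t_0$. Summing a geometric series at each point gives
$$\sum_{i=0}^j2^{ib}1_{B(x,r_i)}\le C2^{jb}u(t_0).$$
Put $m_i=2^{ib}V(x,r_i)$ and $S_j=\sum_{i\le j}m_i$. Integrating and using the mass bound gives $S_j\le C_1m_j$ for all $j$, with $C_1\ge2$. Therefore $S_{j-1}\le(1-1/C_1)S_j$, and
$$V(x,R)=S_0\le C_1(1-1/C_1)^j2^{jb}V(x,r_j).$$
This gives (V) with $2^a=(1-1/C_1)2^b$, so that $0<a<b$. ∎

**Proposition 3.4.** *(PI) and (CS) hold.*

*Proof of (PI).* Let $B=B(x,r)$, $U=B(x,r/\delta_0)$ and $t=\Psi(r/\delta_0)$. Let $0\le g\le1$ be in the domain. By Lemma 3.1, either $P_tg\ge1/4$ on $B$ or $P_tg\le3/4$ on $B$. By Lemma 2.2(2),
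$$\min\{\mu(B\cap\{g=0\}),\,\mu(B\cap\{g=1\})\}\le16\|P_tg-g\|_2^2\le C\Psi(r)\Gamma(g)(U).$$

Let $m$ be a median of $f\in\mathcal F$ on $B$. For $j\in\mathbb Z$, put $g_j=(f-m-2^j)_+\wedge2^j$ and apply this to $g=2^{-j}g_j$. We get
$$2^{jp}\mu(B\cap\{f-m\ge2^{j+1}\})\le C\Psi(r)\Gamma(g_j)(U).$$
By (2.2), $\sum_j\Gamma(g_j)\le\Gamma(f)$. Summing over $j$, and repeating the argument for $-f$, gives $\int_B|f-m|^p\le C\Psi(r)\Gamma(f)(U)$. This implies (PI).

*Proof of (CS).* Normalize so that $r=1$. Let $u$ be the flow in $B_4$ starting from a cutoff for $B_{5/4}\subset B_{3/2}$. By (3.1) there is a fixed $\delta>0$ such that, for $t\le\delta$, we have $u\ge3/4$ on $B_1$ and $u\le1/4$ on $B_3\setminus B_{7/4}$. Let $w=(u-1/4)_+$ on $B_3$, extended by zero. It has compact support in $B_2$.

In (CS) we may assume that $0\le f\le1$. By (2.1) and convexity,
$$|D((1-f^p)w)|^p\le\big((1-f^p)|Dw|+2pf^{p-1}|Df|\big)^p\le(1-f^p)|Dw|^p+(2p)^p|Df|^p.$$
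Use (2.3) with $f^p$ in place of $\varphi$, and integrate in time:
$$\int_0^\delta\!\!\int f^p\,d\Gamma(w(t))\,dt\le C\Gamma(f)(B_2)+C\int_{B_2}f^p\,d\mu.\tag{3.4}$$

The function $\varphi=\delta^{-1}\int_0^\delta(2w(t)\wedge1)\,dt$ does not depend on $f$, and $1_{B_1}\le\varphi\le1_{B_2}$. Approximate it in $L^p$ by Riemann sums. In each subinterval choose a time at which $\int f^pd\Gamma(w(t))$ is at most its average there. These sums have bounded energy by Lemma 2.2(2). Convexity, (A5) and the layer-cake formula show that $\varphi\in\mathcal F$, and that $\int f^pd\Gamma(\varphi)$ is at most $2^p/\delta$ times the left side of (3.4). ∎

## 4. Estimates for quasiminimizers

From now on assume (a). Constants may depend on $Q$. After normalization, (V) gives
$$V(z,\rho)\ge c\Psi(\rho)^a\ge c\rho^N\qquad(z\in B_3,\ \rho\le1),\quad N=a\beta.\tag{4.1}$$

**Lemma 4.1.** *Let $B(x,R)\Subset\Omega$ be small and let $R/2\le r<R$. There is a weight $\zeta$ with $1_{B(x,r)}\le\zeta\le1_{B(x,R)}$ such that, for every $Q$-quasiminimizer $u$, every $w=(u-k)_\pm$ and all $t_1<t_2$,*
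$$\Big[\int w^2\zeta\,d\mu\Big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}\Gamma(w)(B(x,r))\,dt\le\frac C{\Psi(R-r)}\int_{t_1}^{t_2}\!\!\int_{B(x,R)}w^p\,d\mu\,dt.\tag{E}$$

*Proof.* Write $B_s=B(x,s)$. We first construct a cutoff $\varphi$, equal to one on $B_r$ and with compact support in $B_R$, such that for all $f\in\mathcal F$,
$$\Gamma((1-\varphi)f)(B_R)\le C\Gamma(f)(B_R\setminus B_r)+\frac C{\Psi(R-r)}\int_{B_R}|f|^p\,d\mu.\tag{4.2}$$

Put $\rho=(R-r)/(8\sigma)$ and $r'=(R+r)/2$. Take a maximal $\rho$-separated set $\{z_i\}\subset B_{r'}$, and let $\chi_i$ be the cutoff from (CS) for $B(z_i,\rho)$. Set $\varphi=1\wedge\sum\chi_i$. Then $\varphi=1$ on $B_{r'}$.

By locality and bounded overlap, $\Gamma(\varphi)\le C\sum'\Gamma(\chi_i)$, where the sum is over those $i$ with $d(x,z_i)\ge r'-2\rho$. The corresponding balls $B(z_i,\sigma\rho)$ lie in $B_R\setminus B_r$ and have bounded overlap. So (CS) and (2.1) give (4.2) for $f\in\mathcal F\cap C_c$. They also give a bound for $\|(1-\varphi)f\|_{\mathcal F}$ in terms of $\|f\|_{\mathcal F}$. Density and (A5) extend (4.2) to all $f$.

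Now let $r_i=R-(R-r)\lambda^i$, with $\lambda\in(0,1)$ to be chosen. Let $\varphi_i$ be the cutoff just constructed for the radii $r_i<r_{i+1}$. Put $E_i=\int\Gamma(w)(B_{r_i})\,dt$ and $W=\iint_{B_R}w^p$. By (Q) and (4.2), with $K$ independent of $\lambda$,
$$\frac12\Big[\int w^2\varphi_i\,d\mu\Big]_{t_1}^{t_2}+(K+Q^{-1})E_i-KE_{i+1}\le\frac{KW}{\Psi(r_{i+1}-r_i)}.$$
Put $q=K/(K+Q^{-1})$ and choose $\lambda$ with $\lambda^\beta>q$. Multiply by $(1-q)q^i$ and sum over $i\ge0$. The $E_i$ are bounded, so the energy terms telescope to $E_0/Q$. This proves (E) with $\zeta=(1-q)\sum q^i\varphi_i$. ∎

We say that $v$ *satisfies* $(E_-)$ on $B\times[t',t'']$ if the following hold. The function $v$ is nonnegative and continuous in $L^2(B)$, and $v(t)\in\mathcal F_{\rm loc}(B)$ for a.e. $t$. Moreover (E) holds for $w=(k-v)_+$, for all $k>0$, all concentric balls in $B$, and all times in $[t',t'']$.

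**Lemma 4.2.** *For each $\lambda\in(0,1]$ there is $\nu(\lambda)>0$ with the following property. Let $v$ satisfy $(E_-)$ on $Z=B(x,2r)\times[0,T]$, where $\lambda\le T/(k^{2-p}\Psi(r))\le1$. If $|\{v<k\}\cap Z|\le\nu|Z|$, then $v\ge k/2$ on $B(x,r)\times[T/4,T]$.*

By $L^2$-continuity, such a conclusion holds $\mu$-a.e. at every indicated time.

*Proof.* Normalize so that $r=k=1$. Put
$$k_n=\tfrac12+2^{-n-1},\quad r_n=1+2^{-n},\quad t_n=(1-2^{-n})T/4,\quad h_n=2^{-n-2},$$
$$w_n=(k_n-v)_+,\qquad Y_n=|\{w_n>0\}\cap(B_{r_n}\times(t_n,T))|.$$
Apply $(E_-)$, averaging the initial time over $(t_n,t_{n+1})$. With $B'=B_{r_{n+1}+h_n}$ and $C=C(\lambda)\ge1$, this gives
$$\sup_{t_{n+1}\le t\le T}\int_{B'}w_n^2\,d\mu+\int_{t_{n+1}}^T\Gamma(w_n)(B')\,dt\le M_n:=C2^{n\beta}Y_n.$$

We may assume that $Y_n>0$. Put $\rho=C'(M_n/h_n^2)^{1/N}$ with $C'$ large. We claim that
$$Y_{n+1}\le C(\rho/h_n)^pM_n.$$
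If $\sigma\rho>h_n$, this follows from $Y_{n+1}\le M_n$. Otherwise cover $B_{r_{n+1}}$ by balls of radius $\rho$ centred in it, whose $\sigma$-dilates have bounded overlap. These dilates lie in $B'$. By (4.1) and Cauchy–Schwarz, the mean of $w_n(t)$ on each ball is at most $h_n/2$ for $t\ge t_{n+1}$. Since $w_n>h_n$ where $w_{n+1}>0$, the claim follows from Chebyshev's inequality and (PI).

Thus $Y_{n+1}\le Cb^nY_n^{1+p/N}$ for a constant $b$. Hence $Y_n\to0$ if $Y_0$ is small enough. ∎

**Lemma 4.3.** *Normalize so that $r=1$. Given $\alpha,\varepsilon,\delta\in(0,1]$, there is $\kappa\in(0,\varepsilon)$ with the following property. Suppose that $v$ satisfies $(E_-)$ on $B_{8\sigma}\times[0,T]$, and that $\mu(\{v(t)>\varepsilon\}\cap B_2)\ge\alpha$ for a.e. $t$.*

1. *If $p\ge2$ and $T=\delta\kappa^{2-p}$, then $v\ge\kappa/2$ on $B_2\times[T/4,T]$.*
2. *If $p<2$ and $T=\delta$, then $v(t)\ge\kappa/2$ on $B_2$ for some $t\in[0,T]$.*

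*Proof.* Put $\kappa_j=2^{-j}\varepsilon$ and $\kappa=\kappa_n$, with $n$ to be chosen. In both cases $\kappa_j^{2-p}\le T/\delta$ for $j\le n$. So $(E_-)$ gives
$$\int_0^T\Gamma((\kappa_j-v)_+)(B_{4\sigma})\,dt\le C(\kappa_j^2+\kappa_j^pT)\le C\kappa_j^pT/\delta.$$
Let
$$G=\sum_{j=0}^{n-1}\frac{(\kappa_j-v)_+\wedge\kappa_{j+1}}{\kappa_{j+1}}.$$
By (2.2) the energies of the summands add, so $\int_0^T\Gamma(G)(B_{4\sigma})\,dt\le CnT/\delta$.

For a.e. $t$, $G$ vanishes on a subset of $B_4$ of measure at least $\alpha$. Hence (PI) gives $\int_{B_4}G^p\le C\alpha^{-1}\Gamma(G)(B_{4\sigma})$. Since $G=n$ on $\{v<\kappa\}$, this set has density at most $C(\alpha\delta)^{-1}n^{1-p}$ in $B_4\times[0,T]$.

In case (1), take $n$ large and apply Lemma 4.2 with $r=2$ and $k=\kappa$. In case (2), also require $\kappa^{2-p}\le\delta$, and split $[0,T]$ into equal intervals of length between $\kappa^{2-p}/2$ and $\kappa^{2-p}$. The density bound holds on one of them, and Lemma 4.2 applies there. ∎

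Let $u^*(x,t)$ be the infimum of the essential suprema of $u$ over neighbourhoods of $(x,t)$. Then $u\le u^*$ a.e. So it suffices to prove the conclusion of (H) whenever $u^*(x,t)\ge k$. Write $\nu_0=\nu(1)$.

**Lemma 4.4.** *Let $\gamma>\max(0,2-p)$, and let $\varepsilon>0$ be sufficiently small, depending on $\gamma$. After normalization, let $u\ge0$ be a $Q$-quasiminimizer near $\overline{B_1}\times[-1,1]$ with $u^*(x,0)\ge1$. Then there are $K\ge1$ and a ball $B(z,2\rho)\subset B_{1/2}$, with $\Psi(\rho)=\varepsilon K^{-\gamma}$, such that*
$$\mu(\{u(s)>K/4\}\cap B(z,2\rho))\ge\nu_0V(z,2\rho)$$
*for a set of times $s\in(-1/2,1/2)$ of positive measure.*

*Proof.* Put $k_j=(5/4)^j$, $\Psi(\rho_j)=\varepsilon k_j^{-\gamma}$ and $T_j=k_j^{2-p}\Psi(\rho_j)$. For small $\varepsilon$, both $\sum2\rho_j$ and $\sum T_j$ are less than $1/2$.

Start at $(z_0,s_0)=(x,0)$. Given $(z_j,s_j)$ with $u^*(z_j,s_j)\ge k_j$, let
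$$Z_j=B(z_j,2\rho_j)\times(s_j-T_j/2,\,s_j+T_j/2).$$
If $u^*\ge k_{j+1}$ at some point of $Z_j$, take it as the next point. Since $u$ is locally bounded, the process stops at some $j$. Then $v=k_{j+1}-u\ge0$ on $Z_j$.

If $\{v<k_j\}=\{u>k_j/4\}$ had density at most $\nu_0$ in $Z_j$, Lemma 4.2 would give $u\le3k_j/4$ near $(z_j,s_j)$. This is impossible. Take $K=k_j$ and $z=z_j$, and apply Fubini's theorem. ∎

## 5. Sufficiency for p ≥ 2: (a) implies (c)

**Lemma 5.1.** *Let $p\ge2$ and $\alpha\in(0,1]$. There are $\vartheta>0$ and $\eta\in(0,1)$ with the following property. Put $\tau=k^{2-p}\Psi(r)$. Let $u\ge0$ be a $Q$-quasiminimizer near $\overline{B(x,8\sigma r)}\times[0,\vartheta\tau]$ with*
$$\mu(\{u(0)\ge k\}\cap B(x,r))\ge\alpha V(x,r).$$
*Then $u\ge\eta k$ on $B(x,2r)\times[\vartheta\tau/4,\vartheta\tau]$.*

*Proof.* Normalize so that $r=k=1$. For $0<l\le1$, (E) with the radii $1$ and $2$ gives
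$$\int(1-u(t)/l)_+^2\,\zeta\,d\mu\le\int\zeta\,d\mu-\alpha+Cl^{p-2}t.$$
The left side is at least $\int\zeta\,d\mu-C\varepsilon-\mu(\{u(t)>\varepsilon l\}\cap B_2)$. Taking $\varepsilon=\delta=c\alpha$, we obtain
$$\mu(\{u(t)>\varepsilon l\}\cap B_2)\ge\alpha/2\qquad\text{if }t\le\delta l^{2-p}.\tag{5.1}$$
If $p=2$, take $l=1$ and apply Lemma 4.3(1).

If $p>2$, put
$$\ell(t)=(1+t/\delta)^{-1/(p-2)},\qquad s=\delta\log(1+t/\delta),\qquad v(s)=u(t)/\ell(t).$$
Then $ds=\ell^{p-2}dt$, and (5.1) gives $\mu(\{v(s)>\varepsilon\}\cap B_2)\ge\alpha/2$.

We check that $v$ satisfies $(E_-)$. Fix a level $h>0$ and partition a time interval by points $t_i$. On $[t_i,t_{i+1}]$, apply (E) to $(h\ell(t_i)-u)_+$ and divide by $\ell(t_i)^2$. Since $\ell$ decreases and $u\ge0$,
$$\Big(h-\frac{u(t_{i+1})}{\ell(t_{i+1})}\Big)_+\le\Big(h-\frac{u(t_{i+1})}{\ell(t_i)}\Big)_+,$$
and, for $t\ge t_i$,
$$\ell(t)^p\,\Gamma((h-v)_+)\le\Gamma((h\ell(t_i)-u)_+).$$
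After these substitutions the time terms telescope. Summing and refining the partition gives $(E_-)$ in the variable $s$.

Let $\kappa$ and $T$ be given by Lemma 4.3(1), and put $\vartheta=t(T)$. The function $t(s)$ is convex and vanishes at zero, so $t(T/4)\le\vartheta/4$. The lemma follows with $\eta=\ell(\vartheta)\kappa/2$. ∎

*Proof of (c).* Normalize so that $r=k=1$, $t=0$ and $u^*(x,0)\ge1$. Let $\vartheta,\eta$ be the constants of Lemma 5.1 for $\alpha=1$, and let $\eta'$ be the constant for $\alpha=\nu_0$. Define $\gamma>0$ by $\eta=2^{-p/\gamma}$.

Take $K,z,\rho,s$ from Lemma 4.4, with $\varepsilon$ to be fixed. Put $\bar\rho=\Psi^{-1}(\varepsilon)$, and choose $m\ge0$ with $2^m\rho\le\bar\rho<2^{m+1}\rho$.

Starting at time $s$, apply Lemma 5.1 on $B(z,2\rho)$ with $\alpha=\nu_0$. Then apply it $m$ times with $\alpha=1$ and the radii $2\rho,\dots,2^m\rho$. We have
$$K^\gamma=\Psi(\bar\rho)/\Psi(\rho)\ge C_\Psi^{-1}2^{mp}.$$
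So every level that occurs is at least
$$\eta^m\eta'K/4\ge b:=\eta'C_\Psi^{-1/\gamma}/4,$$
and $b$ is independent of $\varepsilon$ and $K$. The time used is at most $Cb^{2-p}\sum_{i=1}^{m+1}\Psi(2^i\rho)\le C\varepsilon$.

Fix $\varepsilon$ so that this time is at most $1/2$ and $16\sigma\bar\rho\le1$. We have found $s'\in(-1,1)$ such that $u(s')\ge b$ on $B(z,\bar\rho)$.

Since $\bar\rho\ge c\varepsilon^{1/p}$, we can fix $n\ge2/\bar\rho$, depending only on the constants, so large that
$$S:=\vartheta\varepsilon\sum_{i=0}^{n-1}(b\eta^i)^{2-p}\ge12.$$
Any $y\in B_1$ is joined to $z$, through $x$, by points $z=y_0,\dots,y_n=y$ of $B_1$ with $d(y_i,y_{i+1})\le\bar\rho$. Apply Lemma 5.1 successively on the balls $B(y_i,\bar\rho)$ with the levels $b\eta^i$. Each application may start at any time supplied by the previous one. Hence $u(t)\ge b\eta^n$ on $B(y,\bar\rho)$ for all
$$t\in s'+[S/4,S]\supset[S/3,2S/3].$$
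This is (H) with $\theta=S/3$. The proof used only the cylinder $B_2\times(-1,4\theta)$. ∎

## 6. Sufficiency for p < 2: (a) implies (b)

Let $p<2$. Since $1/a>2-p$, we may take $\gamma=1/a$ in Lemma 4.4. By (4.1), the ball found there satisfies $KV(z,2\rho)\ge cK\Psi(\rho)^a=c\varepsilon^a$.

Undoing the normalization gives the following mass estimate. Let $\tau=k^{2-p}\Psi(r)$, and let $u\ge0$ be a solution near $\overline{B(y,r)}\times[t-\tau,t+\tau]$. Then
$$u^*(y,t)\ge k\quad\Longrightarrow\quad\int_{B(y,r)}u(s)\,d\mu\ge ckV(y,r)\tag{6.1}$$
for a set of times $s\in(t-\tau,t+\tau)$ of positive measure.

**Lemma 6.1.** *There are $\delta,\eta\in(0,1)$ with the following property. Normalize so that $r=1$. Let $f\in\mathcal F$ be bounded and nonnegative, vanish off $B_{1/4}$, and have $\int f=1$. Then its Dirichlet flow $v$ in $B_{9\sigma}$ satisfies $v\ge\eta$ on $B_2\times[\delta/16,\delta/2]$.*

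*Proof.* Recall that $\int v(t)\le1$.

*Half of the mass stays in $B_2$.* Extended by zero, $v$ is a solution on $(B_{9\sigma}\setminus\overline{B_{1/4}})\times\mathbb R$. So (6.1), with radius $1/4$, gives $v\le C$ on $(B_3\setminus B_{3/4})\times\mathbb R$.

Cover $E=\overline{B_2}\setminus B_1$ by boundedly many balls of radius $1/8$ centred in $E$. On each of them apply (E) with $w=v$, the radii $1/8$ and $1/4$, and initial time zero. This gives $\int_0^t\Gamma(v)(E)\,ds\le Ct$.

Let $\varphi$ be the cutoff from (CS) for $B_1$. Its energy measure is carried by $E$. It has mass at most $C$, by (CS) applied to a function equal to one on $B_\sigma$. Use $\psi=-\lambda\varphi$ in Lemma 2.2(4), apply (A2) on $E$, and let $\lambda\downarrow0$. We get
$$-\frac d{dt}\int v\varphi\,d\mu\le\Gamma(v)(E)^{1-1/p}\,\Gamma(\varphi)(E)^{1/p}.$$
By Hölder's inequality, $\int_{B_2}v(t)\ge1-Ct\ge1/2$ for $t\le\delta$, where $\delta$ is small and fixed.

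*The mass is not concentrated.* Suppose that $v^*(y,t)\ge K\ge1$ with $y\in B_2$ and $t\ge\delta/2$. Define $\rho\le1$ by $K^{2-p}\Psi(\rho)=\delta/4$. Then (6.1) and (4.1) give
$$1\ge cKV(y,\rho)\ge c\,\delta^aK^{1-a(2-p)}.$$
The exponent of $K$ is positive. Hence $v\le C$ on $B_2\times[\delta/2,\delta]$.

Together these two facts give $\mu(\{v(t)>c\}\cap B_2)\ge c$ for $t\in[\delta/2,\delta]$. By Lemma 4.3(2), $v(t')\ge c$ on $B_2$ for some $t'$ in this interval. Finally, (2.4) carries the lower bound back to every $t\in[\delta/16,\delta/2]$. ∎

*Proof of (b).* After normalization, let $u\ge0$ be a solution near $\overline{B_{10\sigma}}\times[-1,1]$ with $u^*(x,0)\ge1$. Let $\lambda>0$ be a small constant, so that $\rho=\Psi^{-1}(\lambda)\le1/8$. By (6.1) and (4.1), there is $s\in(-\lambda,\lambda)$ with $u(s)\in\mathcal F_{\rm loc}$ and
$$\int_{B_\rho}u(s)\,d\mu\ge m:=c\lambda^a.$$
Put $T=m^{2-p}\le1$. Since $a(2-p)<1$, we can fix $\lambda$ so small that $\lambda\le\delta T/16$.

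Multiply $u(s)$ by a cutoff for $B_{1/8}\subset B_{1/4}$ and by a constant at most one. This gives a function $f\le u(s)$ of mass exactly $m$. Let $v(t)=P_{t-s}f$ be its Dirichlet flow in $B_{9\sigma}$.

Put $\psi=(v-u)_+$. Test the equation for $v$ with $\psi$ and the equation for $u$ with $-\psi$, and add. The energy terms cancel by (2.2), leaving $\frac d{dt}\int\psi^2\,d\mu\le0$. Hence $v\le u$ for $s\le t\le1$.

By Lemma 6.1 and the scaling in Lemma 2.2(3), $u(t)\ge\eta m$ on $B_2$ for all
$$t\in s+[\delta T/16,\delta T/2]\supset[\delta T/8,\delta T/4].$$
This is (H) with $\theta=\delta T/8$ and $A=\max\{10\sigma,1/(\eta m)\}$. The theorem is proved. ∎
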